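\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{lemdef}[thm]{Lemma-Definition}
\newtheorem{prop}[thm]{Proposition}
{\theoremstyle{definition} \newtheorem{rem}[thm]{Remark}}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ab}{\mathrm{ab}}


\begin{document}

\title[The leading term of the Broadhurst--Kreimer formula]{The leading term of the Broadhurst--Kreimer formula is correct up to a factor $0.986^r$ in depth $r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Broadhurst--Kreimer conjecture predicts that, in a fixed depth $r$ and modulo $\zeta(2)$, the number of independent motivic multiple zeta values of large weight is asymptotic to $b_r$ times the number of totally odd indices, where $\sum b_rt^r=1/(1-t+t^2/6)$. We show that in every depth, this prediction is correct up to a factor lying between $0.986^r$ and $1$. We also show that when the prime $p$ tends to infinity, the motivic multiple polylogarithms of weight $r$ at $p$-th roots of unity fill a limiting proportion $u_r$ of the Deligne--Goncharov bound, and that $1.37\cdot0.778^r\leq u_r\leq1.37\cdot0.789^r$ for $r\geq2$. The lower bounds rely on a free ideal attached to a subgroup of index two, on the nearly free action of a space of derivations on its generators, and on the Voronoi complexes of rank $\leq4$. The equality $u_r=b_r$ is left open for $r\geq5$.
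\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
{\footnotesize \tableofcontents}

\section{Introduction}

The multiple zeta value (MZV)
$$
\zeta(n_1,\ldots,n_r):=\sum_{0<k_1<\cdots<k_r}k_1^{-n_1}\cdots k_r^{-n_r},\qquad n_i\geq1,\quad n_r\geq2,
$$
has weight $n_1+\cdots+n_r$ and depth $r$. Let $\mathcal A$ be the algebra of motivic MZVs modulo $\zeta(2)$. It is graded by the weight and carries the increasing depth filtration $\mathfrak D$. Its weight-graded dimensions are known (\cite{DG,Br1}). Their refinement by the depth is the subject of the Broadhurst--Kreimer conjecture (\cite{BK}), whose motivic form (\cite{Br2}) reads
$$
\sum_{n,r}\dim(\mathrm{gr}^{\mathfrak D}_r\mathcal A[n])\,s^nt^r=\frac1{1-\mathbb Ot+\mathbb St^2-\mathbb St^4},\qquad
\mathbb O:=\frac{s^3}{1-s^2},\quad\mathbb S:=\frac{s^{12}}{(1-s^4)(1-s^6)}.
$$
Fix $r$ and let $n\to\infty$ with $n\equiv r$ mod $2$. The number of indices whose entries are all odd is asymptotic to $N_{n,r}:=(n/2)^{r-1}/(r-1)!$, and the conjectured dimension is asymptotic to $b_rN_{n,r}$, where
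$$
\sum_{r\geq0}b_rt^r:=\frac1{1-t+t^2/6}=1+t+\tfrac56t^2+\tfrac23t^3+\tfrac{19}{36}t^4+\tfrac5{12}t^5+\cdots.
$$
The study of depths $2$ and $3$ goes back to Zagier and Goncharov (\cite{G1,G2,IKZ}). The series $\mathbb S$ counts the Ihara--Takao relations, which come from period polynomials (\cite{Sch}). Homological forms of the conjecture are discussed in \cite{Br2,EL}, and its totally odd part in depth $4$ in \cite{Ta}. The recent proof of the Deligne--Drinfeld conjecture by OpenAI (see \cite{Wi}) concerns the weight grading and does not determine these dimensions.

A parallel problem arises for the algebra $\mathcal A^{(N)}$ of motivic multiple polylogarithms at $N$-th roots of unity, taken modulo $2\pi i$. An upper bound for its graded dimensions is given in \cite{DG}. It is attained for a few small values of $N$ (\cite{De}). For $N=p$ a large prime, the bound in weight $r$ is asymptotic to $(p/2)^r$, and Goncharov found that cusp forms prevent it from being attained already in weight $2$. Weights $2$ and $3$ are studied in \cite{G1,G2,Zh}, and the link with $\GL_4(\Z)$ in \cite{G3}. We know of no published estimate of the leading constant valid for all $r$ and close to $b_r$, in either problem.

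Define rational numbers $c_r$ by $c_0:=1$ and
$$
(2^r-1)c_r=\sum_{m=1}^r2^{r-m}q^*_mc_{r-m},\qquad q_m^*:=1/m\text{ for }m\leq4,\quad q^*_m:=2^{2-m}\text{ for }m\geq4.
$$
Then $c_r=b_r$ for $r\leq4$, while $c_5=925/2232$ and $b_5=930/2232$. We prove:

\begin{thm}[see Theorems \ref{thm:u} and \ref{thm:main}]
Let $r\geq1$.

(a) When $p\to\infty$ among the primes, $\dim(\mathcal A^{(p)}[r])/(p/2)^r$ has a limit $u_r$.

(b) When $n\to\infty$ with $n\equiv r$ mod $2$, one has
$$
(u_r-o(1))N_{n,r}\leq\dim\mathrm{gr}^{\mathfrak D}_r\mathcal A[n]\leq(b_r+o(1))N_{n,r}.
$$

(c) One has $0.986^r\,b_r\leq c_r\leq u_r\leq b_r$. If $r\geq2$, then $1.37\cdot0.778^r\leq u_r\leq1.37\cdot0.789^r$.
\end{thm}

This falls short of the conjectured leading term, which would follow from $u_r=b_r$. We obtain this equality only for $r\leq4$, a range in which the method is essentially Goncharov's. The lower bounds concern motivic values, and say nothing about the linear independence of real numbers.

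The proof is organized as follows. Both dimensions are, up to negligible terms, ranks of one element $\theta_r\in\Z[\GL_r(\Z)]$, acting on functions on $(\Z/p)^r$ in the first case and on polynomials in the second. By L\"uck's approximation theorem, the normalized rank on functions has a limit $u_r$, which is unchanged if $\Z/p$ is replaced by $\Z/2p$ or $\Z/4p$ (\S\ref{sect:2}). We exploit this by comparing the Lie algebras attached to the two latter groups. The second is an extension of the first by a free Lie algebra, which gives a functional equation
$$
u(2t)(1-q(t))=u(t),\qquad u(t):=\sum u_rt^r,
$$
where $q(t)=\sum q_mt^m$ counts free generators. The central step is the inequality $q_{m+1}\geq q_m/2$ (Proposition \ref{prop:q}). It comes from an explicit module, in which any relation is invariant under two reflections and therefore under a translation. The values $q_1,\ldots,q_4$ are computed in \S\ref{sect:4}. In \S\ref{sect:5}, the rank on polynomials is bounded from below by reduction modulo a large prime, and from above by locating the mass of period polynomials on the unit torus. These results are combined in \S\ref{sect:6}.

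\medskip
{\bf Notation.} Vector spaces and Lie algebras are over $\Q$ unless stated otherwise. The part of degree $m$ of a graded space $M$ is $M[m]$. The enveloping algebra and the abelianization of a Lie algebra $\mathfrak g$ are $U(\mathfrak g)$ and $\mathfrak g^{\ab}$. The rank of an operator $\theta$ on a space $M$ is $\rk(\theta|M)$. A function of several variables is called \emph{even} if it is even in each of them. The constants implied by $O$ and $o$ may depend on the fixed integers $r$ and $m$.

\section{The Lie algebras $\mathfrak q_A$ and the constants $u_r$}\label{sect:2}

In \S\ref{sect:21}, we attach a graded Lie algebra $\mathfrak q_A$ to a finite abelian group $A$, and express the dimensions of $U(\mathfrak q_A)$ through operators $C_r$. In \S\ref{sect:22}, we view $C_r$ as an element of a group ring. The constants $u_r$ are defined in \S\ref{sect:23}.

\subsection{The Lie algebra $\mathfrak q_A$ and the operators $C_r$}\label{sect:21}

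For $S$ a finite set, let $\mathfrak f_S$ be the free Lie algebra on generators $x_a$ ($a\in S$) of degree $1$, and let $\mathcal T_S:=U(\mathfrak f_S)$. For $a\neq b$, let $t_{ab}=t_{ba}$ be the derivation such that $x_a\mapsto[x_a,x_b]$, $x_b\mapsto[x_b,x_a]$, and which kills the other generators. For distinct $a,b,c,d$, one has the infinitesimal braid relations
\begin{equation}\label{eq:braid}
[t_{ab},t_{cd}]=0,\qquad[t_{ab},t_{ac}+t_{bc}]=0.
\end{equation}
For $A$ a finite abelian group and $f:A\to\Q$ even, set $D_f:=\sum_{\{a,b\}}f(a-b)t_{ab}$, so that
$$
D_f(x_a)=\sum_{b\in A}f(a-b)[x_a,x_b].
$$
We define $\mathfrak q_A$ as the graded Lie algebra of derivations of $\mathfrak f_A$ generated by the $D_f$.

For $f$ an even function of one variable and $g$ a function of $r-1$ variables in any abelian group, set
$$
(f\circ g)(a_1,\ldots,a_r):=f(a_1)g(a_2,\ldots,a_r)+\sum_{i=1}^{r-1}f(a_{i+1}-a_i)\big(g(\ldots,\widehat{a_{i+1}},\ldots)-g(\ldots,\widehat{a_i},\ldots)\big).
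$$
This is the linearized Ihara action (\cite{Br2}, \S6). Let $C_r$ be the linear map
$$
f_1\otimes\cdots\otimes f_r\mapsto f_1\circ(f_2\circ(\cdots\circ f_r)).
$$
Let $\rho_r(A)$ be its rank on the space of even functions on $A^r$, with $\rho_0(A):=1$.

\begin{lem}\label{lem:rank}
For $r\geq1$, one has $\dim U(\mathfrak q_A)[r]=\rho_r(A)-\rho_{r-1}(A)$.
\end{lem}

\begin{proof}
For $\psi\in\mathfrak f_A$, let $D_\psi$ be the derivation which commutes with the translations of $A$ and takes $x_0$ to $[x_0,\psi]$. Let $s_\psi$ be the operator $w\mapsto\psi w+D_\psi(w)$ on $\mathcal T_A$. One computes $[s_\psi,s_\varphi]=s_\chi$, where $\chi=[\psi,\varphi]+D_\psi\varphi-D_\varphi\psi$. So the $s_\psi$ form a Lie algebra $\mathfrak i$.

The element $s_{\psi_1}\cdots s_{\psi_k}(1)$ is congruent to $\psi_1\cdots\psi_k$ modulo products of fewer than $k$ Lie elements. By the Poincar\'e--Birkhoff--Witt (PBW) theorem, evaluation at $1$ is therefore injective on $U(\mathfrak i)$.

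Identify $\mathcal T_A[r]$ with the space of functions on $A^r$. If $\psi=\sum f(a)x_a$ with $f$ even, then $D_\psi=D_f$ and $s_\psi(g)=f\circ g$. Hence the Lie subalgebra $\tilde{\mathfrak q}\subset\mathfrak i$ generated by these elements satisfies $\dim U(\tilde{\mathfrak q})[r]=\rho_r(A)$. The kernel of the surjection $\tilde{\mathfrak q}\to\mathfrak q_A$, $s_\psi\mapsto D_\psi$, is the line spanned by $s_{x_0}$, since the centralizer of $x_0$ in $\mathfrak f_A$ is $\Q x_0$. The statement follows by PBW.
\end{proof}

\subsection{The symbol map $I$ and the element $\theta_r$}\label{sect:22}

Let $\Lambda$ be a lattice of rank $r$. For $v\in\Lambda$, write $[v]:=\{\pm v\}$. Let $W(\Lambda)$ be the vector space with basis the \emph{words} $[v_1]\cdots[v_r]$, where $(v_1,\ldots,v_r)$ is a basis of $\Lambda$. For such a basis, define $I(v_1,\ldots,v_r)\in W(\Lambda)$ by $I(\emptyset):=1$ and
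$$
I(v_1,\ldots,v_r):=[v_1]I(v_2,\ldots,v_r)+\sum_{i=1}^{r-1}[v_{i+1}-v_i]\big(I(\ldots,\widehat{v_{i+1}},\ldots)-I(\ldots,\widehat{v_i},\ldots)\big).
$$
Let $P(\Lambda)\subset W(\Lambda)$ be the span of these elements.

Set $\Gamma:=\GL_r(\Z)$, and let $\varepsilon\in\Z[\Gamma]$ be the sum of the $2^r$ diagonal matrices. With $(e_i)$ the standard basis of $\Z^r$, write $I(e_1,\ldots,e_r)=\sum_\gamma n_\gamma[\gamma e_1]\cdots[\gamma e_r]$ with $n_\gamma\in\Z$, and set
$$
\theta_r:=\sum_\gamma n_\gamma\gamma\,\varepsilon\in\Z[\Gamma].
$$
The group $\Gamma$ acts on functions on $A^r=\mathrm{Hom}(\Z^r,A)$ by $(\gamma F)(a):=F(a\circ\gamma)$. Comparing the recursions for $I$ and $C_r$, one sees that $\theta_r$ acts as $2^rC_r$ composed with the projection on even functions. The same holds for polynomial functions on $\Q^r$.

For any $\Q[\Gamma]$-module $M$, the image of $\theta_r$ in $M$ is the image of the map $\mathrm{Hom}_\Gamma(W(\Z^r),M)\to M$ given by evaluation at $I(e_1,\ldots,e_r)$.

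\subsection{The constants $u_r$}\label{sect:23}

We use the approximation theorem of \cite{Lu} in the following form (\cite{ES}, \S6).

\begin{thm}\label{thm:luck}
Let $(X_i)$ be a sequence of finite $\Gamma$-sets such that for each $\gamma\neq1$, the proportion of points of $X_i$ fixed by $\gamma$ tends to $0$. For any matrix $\theta$ over $\Q[\Gamma]$, the ratio $\rk(\theta|\Q[X_i])/|X_i|$ converges. Its limit is the von Neumann rank of $\theta$, and in particular does not depend on $(X_i)$.
\end{thm}

Let $\Gamma(p)\subset\Gamma$ be the principal congruence subgroup of level $p$.

\begin{lemdef}\label{lem:u}
There is a real number $u_r$ such that, when $p\to\infty$ among the primes:

(a) $2^r\rk(\theta_r|\Q[\Gamma/\Gamma(p)])/[\Gamma:\Gamma(p)]\to u_r$;

(b) $\dim U(\mathfrak q_A)[r]=(u_r+o(1))(|A|/2)^r$, where $A=\Z/p\times\Z/k$ and $k\geq1$ is fixed.

We set $u_0:=1$ and $u(t):=\sum u_rt^r$.
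\end{lemdef}

\begin{proof}
Let $\gamma\neq1$. For $p$ large, $\gamma$ has no fixed point in $\Gamma/\Gamma(p)$ and fixes a proportion $\leq1/p$ of $A^r$. So Theorem \ref{thm:luck} applies to both sequences, and one takes for $u_r$ the von Neumann rank of $\theta_r$ multiplied by $2^r$. Then (b) follows from Lemma \ref{lem:rank}, since $\rho_{r-1}(A)\leq|A|^{r-1}$.
\end{proof}

\section{A free ideal and the functional equation for $u(t)$}\label{sect:3}

In \S\ref{sect:31}, we show that a subgroup of index two gives rise to a free ideal $\mathfrak s$. In \S\ref{sect:32}, for the group $\Z/p\times\Z/4$, we embed $\mathfrak s$ in a Lie algebra $\mathfrak p$ and compute the action of a family of derivations on $\mathfrak p^{\ab}$. In \S\ref{sect:33}, we transfer the result to $\mathfrak s^{\ab}$ and derive the functional equation.

\subsection{The ideal $\mathfrak s$}\label{sect:31}

Let $S$ be a finite abelian group, let $E\subset S$ be a subgroup of index $2$, and let $O:=S\setminus E$. For $c\in O$, set $Z_c:=\sum_{a\in E}t_{a,a+c}$. Let $\mathfrak l$ be the Lie algebra of derivations of $\mathfrak f_S$ generated by the $Z_c$. Let $\mathfrak e\subset\mathfrak q_S$ be generated by the $D_f$ with $f$ supported in $E$.

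\begin{lem}\label{lem:free}
(a) $\mathfrak l$ is freely generated by the $Z_c$.

(b) For $f$ even and supported in $E$, one has $[D_f,Z_c]=\sum_{c'\in O}f(c-c')[Z_c,Z_{c'}]$.

(c) One has $\mathfrak e\simeq\mathfrak q_E$ and $\mathfrak q_S=\mathfrak s\rtimes\mathfrak e$, where $\mathfrak s:=\mathfrak q_S\cap\mathfrak l$ is a free graded Lie algebra.
\end{lem}

\begin{proof}
(a) Each $t_{ab}$ preserves the ideal generated by any set of generators. On the quotient of $\mathfrak f_S$ by the $x_a$ with $a\in E\setminus\{0\}$, the derivation $Z_c$ acts as $t_{0c}$, which does not lower the degree in $x_0$. The part of degree one in $x_0$ is a free $\mathcal T_O$-module generated by $x_0$. Modulo terms of higher degree in $x_0$, $t_{0c}$ acts on it as right multiplication by $-x_c$. These operators generate a free associative algebra.

(b) Let $a\in E$ and $b=a+c$. By \eqref{eq:braid}, one has $[t_{aa'},t_{ab}]=[t_{ab},t_{a'b}]$ for $a'\in E\setminus\{a\}$, and $[t_{bb'},t_{ab}]=[t_{ab},t_{ab'}]$ for $b'\in O\setminus\{b\}$. Setting $c':=b-a'$ in the first case and $c':=b'-a$ in the second, one gets $[D_f,t_{ab}]=\sum_{c'\neq c}f(c-c')[t_{ab},Z_{c'}]$. It remains to sum over $a$.

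(c) $\mathfrak e$ preserves $\mathfrak f_E$ and $\mathfrak f_O$, and a translation intertwines the two actions. Hence $\mathfrak e\simeq\mathfrak q_E$. On the quotient $\mathfrak f_E$ of $\mathfrak f_S$, the action of $\mathfrak e$ is faithful and that of $\mathfrak l$ is zero, so $\mathfrak l\cap\mathfrak e=0$. If $f$ is even and supported in $O$, then $D_f=\sum_{c\in O}f(c)Z_c$. Together with (b), this gives $\mathfrak e\subset\mathfrak q_S\subset\mathfrak l\rtimes\mathfrak e$, whence the decomposition. The freeness of $\mathfrak s$ follows from (a) and the Shirshov--Witt theorem (\cite{Re}, Theorem 2.5).
\end{proof}

\subsection{The Lie algebra $\mathfrak p$ and its abelianization}\label{sect:32}

Let $p$ be an odd prime. Take $A:=\Z/p$, $S:=A\times\Z/4$ and $E:=A\times\{0,2\}$. The free generators of $\mathfrak l$ are
$$
X_a:=Z_{(a,1)},\qquad Y_a:=Z_{(-a,-1)}\qquad(a\in A),
$$
and $\mathfrak q_S$ is generated by $\mathfrak e$ and the $X_a+Y_a$. Let $V$ be the space of even functions on $A$, so that $\dim V=(p+1)/2$. An element $f\in V$ gives two generators of $\mathfrak e$, supported in $A\times\{0\}$ and in $A\times\{2\}$. By Lemma \ref{lem:free} (b), they act on $\mathfrak l$ by the derivations
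\begin{align*}
d_f&:X_a\mapsto\sum_cf(a-c)[X_a,X_c],&Y_a&\mapsto\sum_cf(a-c)[Y_a,Y_c],\\
z_f&:X_a\mapsto\sum_cf(a+c)[X_a,Y_c],&Y_a&\mapsto\sum_cf(a+c)[Y_a,X_c].
\end{align*}
Let $\mathrm{pr}_X,\mathrm{pr}_Y:\mathfrak l\to\mathfrak f_A$ be the morphisms taking $(X_a,Y_a)$ to $(x_a,0)$ and to $(0,x_a)$. Set
$$
\mathfrak p:=\{w\in\mathfrak l\,|\,\mathrm{pr}_X(w)=\mathrm{pr}_Y(w)\},\qquad\mathfrak k:=\mathrm{Ker}(\mathrm{pr}_X)\cap\mathrm{Ker}(\mathrm{pr}_Y)\subset\mathfrak p.
$$
Let $\varphi:U(\mathfrak l)\to\mathcal T_A$ be the linear map such that
$$
\varphi(X_{a_1}\cdots X_{a_k}Y_{b_1}\cdots Y_{b_l}):=x_{b_1}\cdots x_{b_l}x_{a_1}\cdots x_{a_k}\qquad(k\geq1,\ l\geq0),
$$
and which vanishes on all other monomials.

\begin{lem}\label{lem:p}
(a) $\mathfrak p$ is a Lie subalgebra of $\mathfrak l$, stable under $\mathfrak e$ and containing $\mathfrak s$.

(b) $\varphi$ induces isomorphisms $\mathfrak p^{\ab}[m]\simeq\mathcal T_A[m]$ for $m\geq1$.

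(c) Under these isomorphisms, $z_f$ acts by
$$
x_{a_1}\cdots x_{a_m}\mapsto\sum_cf(a_m+c)\,x_cx_{a_1}\cdots x_{a_m}-\sum_cf(a_1+c)\,x_{a_1}\cdots x_{a_m}x_c.
$$
\end{lem}

\begin{proof}
(a) Both projections intertwine $d_f$ with $D_f$ and vanish on the image of $z_f$, so $\mathfrak p$ is stable. Then $\mathfrak p\rtimes\mathfrak e$ contains the generators of $\mathfrak q_S$, whence $\mathfrak s\subset\mathfrak p$.

(b) For $w\in\mathfrak p$, set $\bar w:=\mathrm{pr}_X(w)=\mathrm{pr}_Y(w)$. Write $\sum w'(X)w''(Y)$ for the part of $w$ formed by the monomials consisting of a nonempty word in the $X_a$ followed by a nonempty word in the $Y_a$. For $v,w\in\mathfrak p$, one has
$$
\varphi(vw)=\bar v\bar w+\bar w\bar v+\sum w''\bar vw'+\sum v''\bar wv'.
$$
This is symmetric in $v$ and $w$, so $\varphi$ vanishes on $[\mathfrak p,\mathfrak p]$. One has $\varphi(X_a+Y_a)=x_a$, and for $m\geq2$ the element
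$$
w_{a_1\ldots a_m}:=\mathrm{ad}(X_{a_2})\cdots\mathrm{ad}(X_{a_m})(Y_{a_1})\in\mathfrak k
$$
is mapped to $x_{a_1}\cdots x_{a_m}$. This proves surjectivity.

The map $\mathrm{pr}_X-\mathrm{pr}_Y$ identifies the graded space $\mathfrak l/\mathfrak p$ with $\mathfrak f_A$. By PBW, the Hilbert series of $U(\mathfrak p)$ is $(1-pt)/(1-2pt)$. Its inverse is $1-\sum_{m\geq1}p^mt^m$. As $\mathfrak p$ is free, $\dim\mathfrak p^{\ab}[m]=p^m$, which proves injectivity.

(c) For $m=1$, apply $\varphi$ to $z_f(X_a+Y_a)=\sum_cf(a+c)([X_a,Y_c]+[Y_a,X_c])$. Let $m\geq2$. In $z_f(w_{a_1\ldots a_m})$, the terms where $z_f$ acts on $X_{a_i}$ with $i<m$ belong to $[\mathfrak k,\mathfrak k]\subset[\mathfrak p,\mathfrak p]$. The other terms are obtained by applying $\mathrm{ad}(X_{a_2})\cdots\mathrm{ad}(X_{a_{m-1}})$ to
$$
\sum_cf(a_m+c)[[X_{a_m},Y_c],Y_{a_1}]+\sum_cf(a_1+c)[X_{a_m},[Y_{a_1},X_c]].
$$
The monomials not killed by $\varphi$ are $X_{a_2}\cdots X_{a_m}Y_cY_{a_1}$ for the first sum and $-X_{a_2}\cdots X_{a_m}X_cY_{a_1}$ for the second.
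\end{proof}

\begin{lem}\label{lem:refl}
The kernel of $V\otimes\mathfrak p^{\ab}[m]\to\mathfrak p^{\ab}[m+1]$, $f\otimes w\mapsto z_f(w)$, has dimension $\leq2p^m$.
\end{lem}

\begin{proof}
An element of the source is a function $F(s;a_1,\ldots,a_m)$ on $A^{m+1}$, even in $s$. By Lemma \ref{lem:p} (c), the coefficient of $x_{a_0}\cdots x_{a_m}$ in its image is
$$
F(a_0+a_m;a_1,\ldots,a_m)-F(a_0+a_m;a_0,\ldots,a_{m-1}).
$$
So $F$ is in the kernel iff $F(s;a_1,\ldots,a_m)=F(s;s-a_m,a_1,\ldots,a_{m-1})$ identically. Writing this for $s$ and for $-s$, and using evenness, one obtains
$$
F(s;s-a_m,a_1,\ldots,a_{m-1})=F(s;-s-a_m,a_1,\ldots,a_{m-1}).
$$
Thus $F(s;a_1,\ldots,a_m)$ is invariant under $a_1\mapsto a_1+2s$. For $s\neq0$, it is therefore independent of $a_1$. Such functions form a space of dimension $\leq p^m+(p-1)p^{m-1}$.
\end{proof}

\subsection{The functional equation}\label{sect:33}

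\begin{prop}\label{prop:q}
Define $q(t)=\sum_{m\geq1}q_mt^m$ by $u(2t)(1-q(t))=u(t)$. Then $q_{m+1}\geq q_m/2$ for every $m\geq1$.
\end{prop}

\begin{proof}
Set $Q_m:=\dim\mathfrak s^{\ab}[m]$. By Lemma \ref{lem:free} (c), the Hilbert series of $U(\mathfrak q_E)$ is the product of that of $U(\mathfrak q_S)$ by $1-\sum Q_mt^m$. Replace $t$ by $t/p$ and let $p\to\infty$. Since $|S|=4p$ and $|E|=2p$, Lemma-Definition \ref{lem:u} (b) gives $Q_m/p^m\to q_m$.

Let $\mathfrak v$ be the free Lie algebra on $V$, placed in degree $1$, acting on $\mathfrak p$ and $\mathfrak s$ through the $z_f$. Set $\mathfrak g:=\mathfrak s\rtimes\mathfrak v$ and $\mathfrak h:=\mathfrak p\rtimes\mathfrak v$, so that $\mathfrak g\subset\mathfrak h$. As $\mathfrak s$, $\mathfrak p$ and $\mathfrak v$ are free, the Hochschild--Serre spectral sequence gives
$$
H_2(\mathfrak g)=\mathrm{Ker}(V\otimes\mathfrak s^{\ab}\to\mathfrak s^{\ab}),\qquad H_2(\mathfrak h)=\mathrm{Ker}(V\otimes\mathfrak p^{\ab}\to\mathfrak p^{\ab}).
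$$
By Shapiro's lemma, $H_2(\mathfrak g)=H_2(\mathfrak h,U(\mathfrak h)\otimes_{U(\mathfrak g)}\Q)$. The coefficient module is a quotient of $U(\mathfrak h)$, and its filtration by the degree has trivial subquotients. Therefore
$$
\dim H_2(\mathfrak g)[m+1]\leq\sum_j\dim H_2(\mathfrak h)[j+1]\cdot\dim U(\mathfrak h)[m-j]=O(p^m),
$$
where the last estimate follows from Lemma \ref{lem:refl} and from $\dim U(\mathfrak h)[i]=O(p^i)$. Hence $Q_{m+1}\geq\frac{p+1}2Q_m-O(p^m)$. One concludes by dividing by $p^{m+1}$ and passing to the limit.
\end{proof}

\section{Computation of $u_r$ for $r\leq4$}\label{sect:4}

In \S\ref{sect:41}, we show that the integrable elements of $W(\Lambda)$ supported on a root system of type $A$ belong to $P(\Lambda)$. In \S\ref{sect:42}, we use the Voronoi complex to deduce a resolution of $P(\Lambda)$ in rank $\leq4$, from which $u_r$ is computed in \S\ref{sect:43}. The idea of relating polylogarithms with sums of Voronoi cells indexed by triangulated polygons is due to Goncharov (\cite{G1,G3}). We phrase it in terms of the bar complex of the Steinberg module, which is used over a field in \cite{CRR}.

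\subsection{Integrable elements and root systems}\label{sect:41}

Let $\St(\Lambda)$ be the rational Steinberg module of $\Lambda\otimes\Q$. It is $\Q$ in rank $1$, and the space of divisors of degree zero on the rational projective line in rank $2$. Concatenation of apartments defines products $\St(\Lambda')\otimes\St(\Lambda'')\to\St(\Lambda'\oplus\Lambda'')$. The associated bar complex is
$$
B_r(\Lambda)\to\cdots\to B_1(\Lambda),\qquad B_k(\Lambda):=\bigoplus_{\Lambda=\Lambda_1\oplus\cdots\oplus\Lambda_k,\ \Lambda_i\neq0}\St(\Lambda_1)\otimes\cdots\otimes\St(\Lambda_k).
$$
One has $B_r(\Lambda)=W(\Lambda)$. The kernel of $B_r(\Lambda)\to B_{r-1}(\Lambda)$ is denoted $H(\Lambda)$, and its elements are called \emph{integrable}.

An \emph{$A$-system} of $\Lambda$ is a set $\Phi=\{[v_i-v_j]\,|\,0\leq i<j\leq r\}$, where $v_0=0$ and $(v_1,\ldots,v_r)$ is a basis. Its elements are identified with the edges of the complete graph on $\{0,\ldots,r\}$. The words of $W(\Lambda)$ with letters in $\Phi$ then correspond to the spanning trees with ordered edges.

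Let $\mathfrak t$ be the Lie algebra with generators $t_{ij}$ indexed by these edges and relations \eqref{eq:braid}. An element $\sigma\in W(\Lambda)$ with letters in $\Phi$ defines a linear form on the free associative algebra on the $t_{ij}$, which vanishes on the monomials that are not spanning trees.

\begin{lem}\label{lem:root}
(a) Such an element $\sigma$ is integrable iff this linear form factors through $U(\mathfrak t)$.

(b) $P(\Lambda)\subset H(\Lambda)$, and the shuffle product maps $P(\Lambda')\otimes P(\Lambda'')$ to $P(\Lambda'\oplus\Lambda'')$.

(c) An integrable element with letters in an $A$-system belongs to $P(\Lambda)$.
\end{lem}

\begin{proof}
(a) Fix two adjacent positions, the letters in the other positions, and the plane spanned by the letters in the two chosen positions. This plane contains two or three elements of $\Phi$. The product takes $[a][b]$ to the divisor $(b)-(a)$. So integrability means that for each of these elements $a$, the form vanishes on the commutator of $a$ with the sum of the others. These are the relations \eqref{eq:braid}.

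(b) Let $\mathfrak t$ act on $\mathcal T_{\{1,\ldots,r\}}$, with $t_{0i}$ acting as left multiplication by $x_i$ and the other $t_{ij}$ as in \S\ref{sect:21}. By its recursive definition, $I(v_1,\ldots,v_r)$ is the form taking $w\in U(\mathfrak t)$ to the coefficient of $x_1\cdots x_r$ in $w\cdot1$. It is therefore integrable by (a). The generators act by coderivations, so $w\mapsto w\cdot1$ is a coalgebra morphism. It follows that the shuffle product of $I(v_1,\ldots,v_k)$ and $I(v_{k+1},\ldots,v_r)$ is the sum of the values of $I$ on the shuffles of the two sequences.

(c) We argue by induction on $r$. For $\tau\in\mathfrak S_r$, the only word in the letters $[v_1],\ldots,[v_r]$ which occurs in $I(v_{\tau(1)},\ldots,v_{\tau(r)})$ is $[v_{\tau(1)}]\cdots[v_{\tau(r)}]$. After subtracting an element of $P(\Lambda)$ with letters in $\Phi$, we may assume that no such word occurs in $\sigma$.

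Then $\sigma$ vanishes on the Lie subalgebra generated by the $t_{0i}$, and also on the one generated by the $t_{ij}$ with $i,j\neq0$. The sum of these subalgebras is $\mathfrak t$. So $\sigma$ vanishes on the primitive elements of $U(\mathfrak t)$, and is a sum of shuffle products of forms of positive degrees.

The algebra $U(\mathfrak t)$ is graded by the length of a monomial together with the partition of $\{0,\ldots,r\}$ into the connected components of its graph. Keeping only the homogeneous terms which contribute to spanning trees, we may assume that in each product, the two factors are supported on forests spanning complementary summands of $\Lambda$. The elements of $\Phi$ in such a summand are the edges of a disjoint union of complete graphs. Gluing these graphs at a vertex shows that they lie in an $A$-system of the summand. One concludes using the induction hypothesis and (b).
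\end{proof}

\subsection{The Voronoi complexes of rank $\leq4$}\label{sect:42}

A Voronoi cell of $\Lambda$ is a cone spanned by the $v\otimes v$, where $v$ runs over the minimal vectors of a positive definite form. We identify it with the corresponding set of $[v]$. Let $\mathcal V_d(\Lambda)$ be spanned by the oriented cells of dimension $d$ whose vectors span $\Lambda\otimes\Q$. The differential is the cellular boundary, from which the faces of smaller rank are omitted. We use the following classical facts for $r\leq4$ (see \cite{LS}).

\begin{itemize}
\item The homology of $\mathcal V(\Lambda)$ is $\St(\Lambda)$, placed in degree $r$, and a basis of $\Lambda$ represents the class of its apartment.
\item Every subset of an $A$-system is a simplicial cell. Every cell of dimension $\leq8$ is of this form, and so is described by a graph on $r+1$ vertices.
\item The union of cells of $\Lambda'$ and $\Lambda''$ is a cell of $\Lambda'\oplus\Lambda''$, and every cell decomposes uniquely into irreducible ones.
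\end{itemize}

Thus $\mathcal V$ is a differential graded algebra for the tensor product given by direct sum decompositions of lattices, and it is free graded commutative on the irreducible cells. Let $\mathcal J$ be its complex of indecomposables. For $r\geq2$, the cell of a graph is irreducible iff the graph is $2$-connected.

\begin{lem}\label{lem:vor}
Let $r\leq4$. Then $H_d(\mathcal J(\Lambda))=0$ for $d<2r-1$, and $H_{2r-1}(\mathcal J(\Lambda))$ is spanned by cycles each of which is supported in one $A$-system.
\end{lem}

\begin{proof}
For $r=1,2$, the irreducible cells are edges and triangles, and the statement is clear. Let $r\in\{3,4\}$.

Let $\mathcal J'\subset\mathcal J(\Lambda)$ be spanned by the cells whose graph is an $(r+1)$-gon with non-crossing chords. Deleting a side of such a polygon gives a reducible cell, so $\mathcal J'$ is a subcomplex. The sides form the unique circuit of length $r+1$ of the cell. Hence $\mathcal J'$ is the direct sum, over the sets $\{w_0,\ldots,w_r\}$ of generators of $\Lambda$ with sum zero taken up to a global sign, of the augmented chain complexes of the simplicial complexes of chords.

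For $r=3$, the complex of chords consists of the three points $[w_0+w_i]$. Any two of them are the diagonals of the quadrilateral given by some cyclic order of the $w_i$, so they lie in one $A$-system together with the sides.

For $r=4$, the chords are the $[w_i+w_j]$, and two of them are compatible iff the pairs of indices are disjoint. This is the Petersen graph. It is connected, with diameter $2$ and girth $5$, so a breadth-first spanning tree gives a basis of its cycle space consisting of $5$-cycles. A $5$-cycle consists of the five diagonals of the pentagon given by some cyclic order of the $w_i$, so it is supported in one $A$-system.

This proves the statement for $\mathcal J'$. It remains to show that $\mathcal J(\Lambda)/\mathcal J'$ has no homology in degrees $\leq2r-1$. For $r=3$, it is spanned by the graphs $K_4$, of degree $6$. For $r=4$, its cells of degree $\leq7$ are:
\begin{itemize}
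\item in degree $6$, the graphs $K_{2,3}$;
\item in degree $7$, the books (three triangles with a common edge) and the graphs $K_4$ with one subdivided edge.
\end{itemize}
The boundary of a book is the graph $K_{2,3}$ obtained by deleting the common edge. This sets up a bijection between these two types of cells, since the deleted vector spans the intersection of the planes spanned by the three paths of length two. So there is no homology in degree $6$, and the differential is injective on the span of the books.

Finally, consider a subdivided $K_4$, and add to it the edge which was subdivided. The irreducible facets of the resulting cell are the given cell, one book and four triangulated pentagons. So every chain of degree $7$ of the quotient is homologous to a combination of books, and there is no homology in degree $7$.
\end{proof}

\begin{prop}\label{prop:res}
For $r\leq4$, the sequence $0\to P(\Lambda)\to B_r(\Lambda)\to\cdots\to B_1(\Lambda)\to0$ is exact.
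\end{prop}

\begin{proof}
In characteristic zero, the bar construction of a graded commutative differential algebra is, for the shuffle product, the symmetric algebra on its Harrison complex. If the algebra is free, the projection of the Harrison complex on the indecomposables, shifted by one, is a quasi-isomorphism (see \cite{Lo}, \S\S4.2 and 4.5). Both statements are natural, and hold in any $\Q$-linear abelian tensor category with exact tensor product.

The algebra morphism $\mathcal V\to\St$ is a quasi-isomorphism. So the homology of the bar complex of $\St$ is the graded symmetric algebra on $H(\mathcal J)$, shifted by one. By Lemma \ref{lem:vor}, its part attached to $\Lambda$ lies in total degrees $\geq2r$. Since $B_k(\Lambda)$ has total degree $r+k$, the complex is exact except at $B_r(\Lambda)$.

Moreover, $H(\Lambda)$ is spanned by shuffle products and by arbitrary lifts of a spanning set of $H_{2r-1}(\mathcal J(\Lambda))$. Consider a cycle supported in an $A$-system $\Phi$. The subsets of $\Phi$ span a free subalgebra of $\mathcal V$, indexed by the summands of $\Lambda$. Applying the above statements to this subalgebra, one obtains a lift with letters in $\Phi$, which belongs to $P(\Lambda)$ by Lemma \ref{lem:root} (c). The shuffle products belong to $P(\Lambda)$ by induction on $r$ and Lemma \ref{lem:root} (b). Hence $H(\Lambda)=P(\Lambda)$.
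\end{proof}

\subsection{The dimension count}\label{sect:43}

\begin{prop}\label{prop:low}
For $1\leq r\leq4$, one has $u_r=b_r$ and $q_r=1/r$.
\end{prop}

\begin{proof}
For a $\Gamma$-module $M$, set $\beta_j(M):=\lim_{p}\dim H_j(\Gamma(p),M)/[\Gamma:\Gamma(p)]$ when this limit exists. By Borel--Serre duality (\cite{BS}), for $p\geq3$,
$$
H_j(\Gamma(p),\St(\Z^r))\simeq H^{r(r-1)/2-j}(\Gamma(p),\Q).
$$
By Theorem \ref{thm:luck}, the $\beta_j(\St(\Z^r))$ are therefore the $\ell^2$-Betti numbers of $\GL_r(\Z)$. These all vanish for $r\geq3$ (\cite{Bo,CG}). For $r\leq2$, the only nonzero ones are $\beta_0(\St(\Z))=1/2$ and $\beta_0(\St(\Z^2))=1/24$.

The module $B_k(\Z^r)$ is a sum, over the compositions of $r$ with $k$ parts, of modules induced from block diagonal subgroups. By Shapiro's lemma and the K\"unneth formula, $\beta_j(B_k(\Z^r))=0$ for $j>0$, and $\beta_0(B_k(\Z^r))$ is the coefficient of $t^r$ in $(t/2+t^2/24)^k$.

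Consider the hyperhomology spectral sequence of $\Gamma(p)$ with coefficients in the resolution of Proposition \ref{prop:res}. Its rows $j>0$ have dimension $o([\Gamma:\Gamma(p)])$. Up to spaces of such dimension, the complex of coinvariants
$$
P(\Z^r)_{\Gamma(p)}\to B_r(\Z^r)_{\Gamma(p)}\to\cdots\to B_1(\Z^r)_{\Gamma(p)}\to0
$$
is therefore exact. By \S\ref{sect:22}, the rank of its first map is $\rk(\theta_r|\Q[\Gamma/\Gamma(p)])$. Hence $2^{-r}u_r=\sum_k(-1)^{r-k}\beta_0(B_k(\Z^r))$. This is the coefficient of $t^r$ in $1/(1-t/2+t^2/24)$, so $u_r=b_r$.

It follows that, modulo $t^5$,
$$
q(t)=1-\frac{u(t)}{u(2t)}\equiv\frac{t-t^2/2}{1-t+t^2/6}\equiv t+\frac{t^2}2+\frac{t^3}3+\frac{t^4}4.\qedhere
$$
\end{proof}

\section{The rank of $C_r$ on polynomials}\label{sect:5}

Let $\mathcal E_d=\mathcal E^r_d$ be the space of even homogeneous polynomials of degree $2d$ in $x_1,\ldots,x_r$. In \S\ref{sect:51}, we show that the normalized rank of $C_r$ on $\mathcal E_d$ is asymptotically at least $u_r$. In \S\ref{sect:52}, we approximate the projector on period polynomials by an explicit operator, and in \S\ref{sect:53} we deduce that this rank is asymptotically at most $b_r$. Both bounds being obvious for $r=1$, we assume $r\geq2$.

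\subsection{Reduction modulo a large prime}\label{sect:51}

The next proof uses the fact that symmetric powers are almost free modules (see \cite{Bry}), whose proof we recall.

\begin{prop}\label{prop:lower}
One has $\liminf_{d\to\infty}\rk(C_r|\mathcal E_d)/\dim\mathcal E_d\geq u_r$.
\end{prop}

\begin{proof}
Let $\ell$ be a prime with $\ell\equiv-1$ mod $4r$, and set $G:=\Gamma/\Gamma(\ell)$. A scalar matrix $\lambda\in G$ satisfies $\lambda^{2r}=1$, hence $\lambda=\pm1$. So $\bar G:=G/\{\pm1\}$ acts faithfully on the projective space $\mathbb P^{r-1}_{\mathbb F_\ell}$.

Let $R$ be the ring of polynomials over $\mathbb F_\ell$ in $x_1,\ldots,x_r$ of even total degree. Apply the normal basis theorem to the function field of $\mathbb P^{r-1}_{\mathbb F_\ell}$, and clear denominators by an invariant. This gives a homogeneous $h\in R$ whose translates under $\bar G$ are linearly independent over $R^{\bar G}$. They span a graded $R^{\bar G}$-submodule which is free over $\mathbb F_\ell[\bar G]$. The quotient is a finitely generated torsion $R^{\bar G}$-module, so its part of degree $2d$ has dimension $O(d^{r-2})$.

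One has $\dim R[2d]\sim2^{r-1}\dim\mathcal E_d$, and the rank of an integer matrix does not increase under reduction. Therefore
\begin{equation}\label{eq:modl}
\liminf_{d\to\infty}\frac{\rk(C_r|\mathcal E_d)}{\dim\mathcal E_d}\geq\frac{2^{r-1}}{|\bar G|}\rk(\theta_r|\mathbb F_\ell[\bar G]).
\end{equation}

Let $K$ be the sum of the absolute values of the coefficients of $\theta_r$. Set $\rho:=\rk(\theta_r|\Q[\bar G])$, which equals $\rk(\theta_r|\Q[G])$ because of the factor $\varepsilon$. A nonzero minor of size $\rho$ of $\theta_r$ on $\Z[\bar G]$ has absolute value $\leq K^\rho$, and is divisible by $\ell^{\rho-\rk(\theta_r|\mathbb F_\ell[\bar G])}$. So the right-hand side of \eqref{eq:modl} is at least
$$
\frac{2^r\rk(\theta_r|\Q[G])}{|G|}-\frac{2^{r-1}\log K}{\log\ell}.
$$
By Lemma-Definition \ref{lem:u} (a), this tends to $u_r$ when $\ell\to\infty$.
\end{proof}

\subsection{Period polynomials on the unit torus}\label{sect:52}

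Extend scalars to $\mathbb C$ and set $X_i:=x_i^2$. View $\mathcal E_d$ as a subspace of $L^2$ of the torus $|X_1|=\cdots=|X_r|=1$, so that the monomials are orthonormal. Call two points of the unit circle \emph{distant} if the angle between them exceeds $2\pi/3$. Two random points are distant with probability $1/3$, and no three points are pairwise distant.

Let $\chi_i$ be the indicator function of the set where $X_i$ and $X_{i+1}$ are distant, and let $s_i$ be the exchange of $X_i$ and $X_{i+1}$. Then $\pi_i:=\chi_i(1-s_i)/2$ is an orthogonal projector. Let $\tilde\pi_i$ be its compression to $\mathcal E_d$.

Let $\mathcal R_d\subset\mathcal E^2_d$ be the space of antisymmetric $F$ such that
$$
F(x^2,y^2)+F(y^2,z^2)+F(z^2,x^2)=0\qquad\text{for }x+y+z=0.
$$
This is the space of even period polynomials of weight $2d+2$. By the Eichler--Shimura theorem, $\dim\mathcal R_d=d/6+O(1)$ (\cite{KZ}, \S1). Let $\Pi_i$ be the orthogonal projector of $\mathcal E_d$ on the span of the products of an element of some $\mathcal R_{d'}$ in the variables $X_i,X_{i+1}$ with a monomial in the other variables.

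\begin{lem}\label{lem:HS}
(a) $C_r$ vanishes on the image of $\Pi_i$.

(b) $\tr((\Pi_i-\tilde\pi_i)^2)=o(\dim\mathcal E_d)$.
\end{lem}

\begin{proof}
(a) The element $I(e_1,\ldots,e_r)$ is integrable, with letters in an $A$-system. As in the proof of Lemma \ref{lem:root} (a), its components in the positions $i,i+1$ are combinations of symmetric tensors and of tensors $[a][b]+[b][c]+[c][a]$ with $a+b+c=0$. The elements of $\mathcal R_{d'}$ vanish on both.

(b) Both operators respect the decomposition of $\mathcal E_d$ according to the monomials in the other variables. There are $O(d^{r-2})$ such monomials, so it suffices to treat the case $r=2$.

Let $(F_j)$ be an orthonormal basis of $\mathcal R_d$. Suppose that the angle between $X_1$ and $X_2$ is $<2\pi/3$. Their square roots can be chosen at an angle $<\pi/3$, and then $Z:=(x_1-x_2)^2$ satisfies $|Z|<1$. One has $F_j(X_1,X_2)=F_j(Z,X_2)-F_j(Z,X_1)$. Evaluation at $(Z,X_k)$ is a linear form on $\mathcal E^2_d$ of squared norm $\sum_{a=0}^d|Z|^{2a}$. By Bessel's inequality,
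$$
\sum_j|F_j(X_1,X_2)|^2\leq4\min\big(d+1,(1-|Z|^2)^{-1}\big).
$$
By dominated convergence, $\sum_j\|(1-\chi_1)F_j\|^2=o(d)$. Since the $F_j$ are antisymmetric, this gives $\tr(\Pi_1\tilde\pi_1)=d/6+o(d)$.

As a function of $X_1/X_2$, $\chi_1$ has mean $1/3$ and $k$-th Fourier coefficient $O(1/|k|)$. So $\tr(\tilde\pi_1)=d/6+O(\log d)$. Since $0\leq\tilde\pi_1\leq1$, one obtains
$$
\tr((\Pi_1-\tilde\pi_1)^2)\leq\tr(\Pi_1)-2\tr(\Pi_1\tilde\pi_1)+\tr(\tilde\pi_1)=o(d).\qedhere
$$
\end{proof}

\subsection{The upper bound}\label{sect:53}

\begin{prop}\label{prop:upper}
One has $\limsup_{d\to\infty}\rk(C_r|\mathcal E_d)/\dim\mathcal E_d\leq b_r$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:HS} (a), $\rk(C_r|\mathcal E_d)\leq\dim\mathrm{Ker}(\sum_i\Pi_i)$.

The $\pi_i$ belong to the algebra of operators $\sum_{\sigma\in\mathfrak S_r}\phi_\sigma\sigma$, where the $\phi_\sigma$ are bounded functions on the torus. This algebra has the trace $\tau(\sum\phi_\sigma\sigma):=\int\phi_1$. As in Szeg\H o's limit theorem, one has
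\begin{equation}\label{eq:szego}
\tr(\tilde\pi_{i_1}\cdots\tilde\pi_{i_k})/\dim\mathcal E_d\to\tau(\pi_{i_1}\cdots\pi_{i_k}).
\end{equation}
Indeed, suppose first that each $\chi_i$ is replaced by a trigonometric polynomial in $X_i/X_{i+1}$. The diagonal coefficient of the product at a monomial then equals the right-hand side as soon as the exponents of this monomial are far enough from $0$ and from each other. This excludes only $O(d^{r-2})$ monomials. The general case follows by approximating $\chi_i$ in $L^2$ by its Fej\'er means, which are bounded by $1$, since the compression of multiplication by $\phi$ has squared Hilbert--Schmidt norm $\leq\|\phi\|_2^2\dim\mathcal E_d$.

By Lemma \ref{lem:HS} (b), \eqref{eq:szego} remains true with $\Pi_i$ in place of $\tilde\pi_i$. So the normalized spectral measure of $\sum_i\Pi_i$ converges weakly to the spectral measure of $\sum_i\pi_i$ for $\tau$. As $\{0\}$ is closed, the upper limit to be estimated is at most the mass $\kappa_r$ of the latter measure at $0$.

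The operators $\pi_i$ act separately on the functions on each $\mathfrak S_r$-orbit of the torus. Their common kernel consists of the functions invariant under the exchange of adjacent distant points. For $J$ a finite set of points of the circle, let $k(J)$ be the number of orderings of $J$ up to such exchanges. Then $r!\kappa_r$ is the expectation of $k(J)$ for $r$ independent uniform points.

For $J\neq\emptyset$, the Cartier--Foata identity (\cite{CF}) states that $\sum_K(-1)^{|K|}k(J\setminus K)=0$, the sum being over the subsets $K\subset J$ of pairwise distant points. These subsets have at most two elements. Taking expectations, one obtains
$$
r!\,\kappa_r-r\,(r-1)!\,\kappa_{r-1}+\frac13\binom r2(r-2)!\,\kappa_{r-2}=0,
$$
that is, $\kappa_r=\kappa_{r-1}-\kappa_{r-2}/6$. Since $\kappa_0=\kappa_1=1$, one has $\kappa_r=b_r$.
\end{proof}

\section{Proof of the dimension estimates}\label{sect:6}

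In \S\ref{sect:61}, we derive the bounds on $u_r$ from \S\S\ref{sect:3}--\ref{sect:5}. In \S\ref{sect:62}, we translate them into statements on $\mathcal A$ and $\mathcal A^{(p)}$.

\subsection{Proof of the bounds on $u_r$}\label{sect:61}

\begin{thm}\label{thm:u}
For $r\geq1$, one has $0.986^r\,b_r\leq c_r\leq u_r\leq b_r$. For $r\geq2$, one has $c_r\geq1.37\cdot0.778^r$ and $b_r\leq1.37\cdot0.789^r$.
\end{thm}

\begin{proof}
Propositions \ref{prop:lower} and \ref{prop:upper} give $u_r\leq b_r$. Propositions \ref{prop:q} and \ref{prop:low} give $q_m\geq q^*_m$ for all $m$, with equality for $m\leq4$. The functional equation reads $(2^r-1)u_r=\sum_{m=1}^r2^{r-m}q_mu_{r-m}$. By induction, $u_r\geq c_r$, with equality for $r\leq4$.

Set $c(t):=\sum c_rt^r$ and $q^*(t):=\sum q^*_mt^m$. Multiplying the identity $c(t)(1-q^*(t/2))=c(t/2)$ by $1-t/4$, one obtains
$$
c(t)\Big(1-\frac{3t}4-\frac{t^3}{96}-\frac{t^4}{192}\Big)=\Big(1-\frac t4\Big)c(t/2).
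$$
The recursion defining $c_r$ implies $c_r\geq c_{r-1}/2$, so the right-hand side has nonnegative coefficients. Therefore
$$
c_r\geq\tfrac34c_{r-1}+\tfrac1{96}c_{r-3}+\tfrac1{192}c_{r-4}\qquad(r\geq4).
$$
For $\gamma:=0.778$, one has $\frac34\gamma^3+\frac\gamma{96}+\frac1{192}>0.3664>\gamma^4$. The values $5/6$, $2/3$, $19/36$, $925/2232$ of $c_2,\ldots,c_5$ satisfy $c_r\geq1.37\gamma^r$. By induction, this holds for all $r\geq2$.

With $\alpha_\pm:=(3\pm\sqrt3)/6$, one has $b_r=\sqrt3(\alpha_+^{r+1}-\alpha_-^{r+1})$. Since $\sqrt3\alpha_+<1.37$ and $\alpha_+<0.789$, one gets $b_r\leq1.37\cdot0.789^r$. Finally, $0.778/0.789>0.986$ and $c_1=b_1$.
\end{proof}

\subsection{Proof of the estimates for $\mathcal A$ and $\mathcal A^{(p)}$}\label{sect:62}

\subsubsection{Review of known results}

(i) Let $p$ be an odd prime. By \cite{DG}, \S5, the graded dual of $\mathcal A^{(p)}$ is $U(\mathfrak g^{(p)})$, where $\mathfrak g^{(p)}$ is the image of the motivic Lie algebra of $\Z[\mu_p,1/p]$ in the free Lie algebra on $e_0$ and $e_\zeta$ ($\zeta\in\mu_p$), equipped with the Ihara bracket. It is generated by $(p-1)/2$ elements in each positive weight. The elements $1-\zeta$, for $\zeta\neq1$ taken up to inversion, are multiplicatively independent. So $\mathfrak g^{(p)}[1]$ consists of the $\sum f(\zeta)e_\zeta$ with $f(\zeta)=f(\zeta^{-1})$ and $f(1)=0$. On Lie elements not involving $e_0$, the Ihara bracket is, up to sign, the bracket of the Lie algebra $\mathfrak i$ from the proof of Lemma \ref{lem:rank}.

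(ii) The motivic Lie algebra $\mathfrak g^{\mathfrak m}$ of $\Z$ is generated by elements $\sigma_{2k+1}$ of weight $2k+1$, $k\geq1$ (\cite{DG}). It acts on $\Q\langle e_0,e_1\rangle$, and the motivic MZVs modulo $\zeta(2)$ are the coefficients of the map $U(\mathfrak g^{\mathfrak m})\to\Q\langle e_0,e_1\rangle$, $w\mapsto w\cdot1$. Thus $\dim\mathfrak D_r\mathcal A[n]$ is the rank of this map in weight $n$, modulo words with more than $r$ letters $e_1$. Each $\sigma_{2k+1}$ raises the number of letters $e_1$ by at least one. The part of $\sigma_{2k_1+1}\cdots\sigma_{2k_r+1}\cdot1$ with exactly $r$ such letters is encoded, injectively and up to a nonzero scalar, by the polynomial $C_r(x_1^{2k_1}\cdots x_r^{2k_r})$ (\cite{Br2}, \S\S2, 4 and 6).

\subsubsection{Dimension estimates}

\begin{thm}\label{thm:main}
Let $r\geq1$.

(a) When $p\to\infty$ among the primes, $\dim\mathcal A^{(p)}[r]=(u_r+o(1))(p/2)^r$.

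(b) When $n\to\infty$ with $n\equiv r$ mod $2$, one has
$$
(u_r-o(1))N_{n,r}\leq\dim\mathrm{gr}_r^{\mathfrak D}\mathcal A[n]\leq(b_r+o(1))N_{n,r}.
$$
\end{thm}

\begin{proof}
(a) By (i), the Lie subalgebra generated by $\mathfrak g^{(p)}[1]$ is isomorphic to $\mathfrak q_{\Z/p}$. There are $O(p^{r-1})$ monomials of weight $r$ in the generators of $\mathfrak g^{(p)}$ which involve a generator of weight $\geq2$. So $\dim\mathcal A^{(p)}[r]=\dim U(\mathfrak q_{\Z/p})[r]+O(p^{r-1})$, and the statement follows from Lemma-Definition \ref{lem:u} (b).

(b) The case $r=1$ is immediate from (ii), so let $r\geq2$ and write $n=r+2d$. Consider the monomials of weight $n$ in the $\sigma_{2k+1}$. Those of length $>r$ do not contribute to $\dim\mathfrak D_r\mathcal A[n]$. Those of length $<r$ are $O(n^{r-2})$ in number, and in particular $\dim\mathfrak D_{r-1}\mathcal A[n]=O(n^{r-2})$. Those of length $r$ correspond to the monomials of $\mathcal E_d$ with no zero exponent, which excludes $O(n^{r-2})$ monomials. Therefore
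$$
\dim\mathrm{gr}^{\mathfrak D}_r\mathcal A[n]=\rk(C_r|\mathcal E_d)+O(n^{r-2}).
$$
Since $\dim\mathcal E_d\sim N_{n,r}$, the statement follows from Propositions \ref{prop:lower} and \ref{prop:upper}.
\end{proof}

\begin{rem}
The restriction $r\leq4$ enters the proof of $u_r=b_r$ only through Proposition \ref{prop:res}. The conjectured leading term therefore holds in every depth $r$ for which the sequence of that proposition is exact. We have not proved this exactness for any $r\geq5$.
\end{rem}

\end{document}
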